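\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Transport by Gaussian velocity fields: anomalous dissipation without white noise in time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study transport by an incompressible Gaussian velocity field with H\"older exponent $\alpha$, whose Fourier modes relax at the rate $|p|^{2\beta}$. Suppose that $\xi=2\alpha+\max(1,2\beta)<2$, and that $d\ge3$, or $d=2$ and $\beta\ge1/2$. We prove that two particles released together are at distance $t^{1/(2-\xi)+o(1)}$ at a small time $t$, however small the molecular diffusivity is, and that a passive scalar is dissipated anomalously. In three dimensions this covers the Kolmogorov exponents $\alpha=\beta=1/3$ and the steady von K\'arm\'an field. In both cases the typical squared distance grows as $t^6$, in place of Richardson's $t^3$.
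\end{abstract}

\section{Introduction}

This paper concerns the advection-diffusion equation
\begin{equation}\label{eq:scalar}
\partial_t\rho+u(t,x)\cdot\nabla\rho=\kappa\Delta\rho,\qquad \rho(0)=\rho_0\in L^2(\R^d),\quad d\ge2,
\end{equation}
with a rough, random, divergence-free velocity $u$. The dissipation is called anomalous if
\[
\EE_\kappa(t)=\|\rho_0\|_2^2-\|\rho(t)\|_2^2=2\kappa\int_0^t\|\nabla\rho(s)\|_2^2\,ds
\]
does not vanish as $\kappa\to0$. The corresponding property of trajectories is spontaneous stochasticity. Let $B^1,B^2$ be Brownian motions, independent of each other and of $u$, and let
\begin{equation}\label{eq:sde}
dX^i_t=u(t,X^i_t)\,dt+\sqrt{2\kappa}\,dB^i_t,\qquad X^1_0=0,\quad X_0^2=y_0,\qquad R_t=X^2_t-X^1_t.
\end{equation}
One asks whether $R_t$ stays away from zero as $\kappa$ and $y_0$ tend to zero. Both properties hold in the Kraichnan model, where $u$ is Gaussian and white in time \cite{K,BGK,LR}. The question of what happens when the same rough field is correlated in time goes back at least to \cite{CGHKV}. The two-point function then satisfies no closed equation, and we know of no proof of either property for any choice of the exponents below.

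We take $u$ to be the centered stationary Gaussian field with the covariance
\begin{equation}\label{eq:cov}
\Gamma(t,x)=\E\{u(t,x)\otimes u(0,0)\}=\int_{\R^d}e^{ip\cdot x-\mu\la p\ra^{2\beta}|t|}\,\frac{|p|^2I-p\otimes p}{\la p\ra^{d+2+2\alpha}}\,dp,
\end{equation}
where $\la p\ra=(1+|p|^2)^{1/2}$ and $\alpha>0$. Either $\mu>0$ and $\beta\ge0$, or $\mu=\beta=0$, in which case the field is steady. For $d=3$ and $\alpha=1/3$ the spatial spectrum is that of von K\'arm\'an, with the Kolmogorov five-thirds law at high frequencies. Set
\begin{equation}
\theta=\max(1,2\beta),\qquad \xi=2\alpha+\theta,\qquad H=\frac1{2-\xi}.
\end{equation}
Our standing assumption is
\begin{equation}\label{eq:ass}
\xi<2,\qquad\text{and}\qquad d\ge3\ \text{ if }\ \beta<1/2.
\end{equation}
In particular, $2\alpha<1\le\theta<\xi<2$. The field is fixed: it has no small parameter and no ultraviolet cut-off.

\subsubsection*{The three ranges of scales}

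The guiding idea comes from the work of Gu and Ryzhik \cite{GR} on the Schr\"odinger equation, with a Gaussian potential that also has a power-law spectrum and power-law relaxation rates. They compare the scale of the probing signal with that of the active modes of the medium. Much longer modes only produce a random phase, and much shorter ones homogenize. The spatial structure of the medium survives only at the critical scale where the two match.

Let the probe now be a pair of particles at distance $r$. The modes of wavelength $\ell$ have amplitude $\ell^\alpha$. To leading order, the long modes translate the pair rigidly with the velocity $U=u(0,0)$. In Fourier variables this is a random phase. It does not separate the particles, but it sweeps them through an eddy of size $\ell$ in a time of order $\ell$. Along a trajectory, the scale $\ell$ thus has the correlation time $\min(\ell,\ell^{2\beta})=\ell^\theta$ and creates a diffusivity $\ell^{\xi}$.

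Over the time $T=r^{2-\xi}$, a scale $\ell\ll r$ should therefore move each particle by $r(\ell/r)^{\xi/2}\ll r$, while a scale $\ell\gg r$ should produce a strain $(r/\ell)^{1-\xi/2}\ll1$. This leaves the critical scales $\ell\approx r$. In one correlation time they change $R$ by a fraction $r^{\alpha+\theta-1}\ll1$ of its size. They are weakly coupled to the pair, and $R$ should be close to a diffusion. As the times $r^{2-\xi}$ are summable over small dyadic $r$, the pair should cross infinitely many scales in a finite time.

\subsection*{The main results}

\begin{theorem}\label{thm:pair}
Assume \eqref{eq:ass}. For every $\eps>0$,
\[
\lim_{t\to0}\ \inf_{0<\kappa\le t^{2H},\ |y_0|\le t^H}\PP\big\{t^{H+\eps}\le|R_t|\le t^{H-\eps}\big\}=1.
\]
\end{theorem}

\begin{theorem}\label{thm:diss}
Assume \eqref{eq:ass} and let $t>0$.

(i) There are $c,\kappa_0>0$ such that, for all $0<\kappa\le\kappa_0$ and all $\rho_0\in L^2(\R^d)$,
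\[
\E\{\EE_\kappa(t)\}\ge c\int_{\R^d}\min(1,|p|^2)\,|\hat\rho_0(p)|^2\,dp .
\]

(ii) If $\rho_0\in L^2\cap C^2$ is not zero, then
$\lim_{\delta\to0}\limsup_{\kappa\to0}\PP\{\EE_\kappa(t)\le\delta\}=0$.
In particular, along any given sequence $\kappa_n\to0$, we have $\limsup_n\EE_{\kappa_n}(t)>0$ almost surely.
\end{theorem}

For $d=3$, $\alpha=1/3$ and $\beta\le1/2$, we get $H=3$. This is the $t^6$ law that Thomson and Devenish \cite{TD} predicted from the sweeping argument; see also \cite{EB}. Theorem~\ref{thm:pair} describes typical pairs. The mean square may be dominated by rare pairs that are swept slowly, and we do not determine it. We also leave aside the range $\xi\ge2$, at whose boundary $H$ becomes infinite, and the case $d=2$, $\beta<1/2$, where the leading diffusion across the sweeping direction vanishes.

Apart from the Kraichnan model, anomalous dissipation has been proved for velocity fields constructed for the purpose, for instance in \cite{DEIJ,CCS,AV,HR}, and in \cite{JS} for a steady field. Rowan \cite{Ro} showed that it can fail for some time-correlated variants of the Kraichnan model. Armstrong, Bou-Rabee and Kuusi \cite{ABK} treat steady self-similar random fields with Hurst exponent close to $-1$, which are distributions. For ensembles of the type \eqref{eq:cov}, scaling arguments, including the role of sweeping, appear in \cite{CGHKV}. Fannjiang \cite{F} obtained the Kraichnan model as a limit of rescaled fields with cut-offs. Recently, Maurelli and Morlacchi \cite{MM} found numerical evidence of particle separation in a sparse planar model with $\alpha=0.2$ and $\beta=0.5$. These exponents satisfy \eqref{eq:ass}.

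In contrast to \cite{GR}, all three ranges are present at once here, and the critical scale moves with the pair. We do not sum the Duhamel series, but expand to second order around a swept path that is restarted at every time. Conditioning on a slightly earlier time in this way is due to Khasminskii \cite{Kh} and, for a weak field swept by a constant flow, to Kesten and Papanicolaou \cite{KP}. The finite range decomposition follows Bauerschmidt \cite{Ba}. Averaging along one path in order to compare two paths is the method of Davie \cite{Da} and of Catellier and Gubinelli \cite{CG}. We also recall, but have not been able to consult, work of Colombo, Hess-Childs and Rowan in which sweeping gives uniqueness of trajectories in random fields of H\"older exponent above $1/2$. We claim no priority for one-particle estimates such as Lemma~\ref{lem:one}.

Section~\ref{s:dec} splits the field into scales. Section~\ref{s:hom} shows that the long and the short modes do not separate the pair, and Section~\ref{s:crit} derives the diffusion created by the critical modes. The theorems are proved in Section~\ref{s:sep}.

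\section{The decomposition into scales and a conditioning lemma}\label{s:dec}

\subsubsection*{The decomposition}

Let $\ell_n=2^{-n}$.

\begin{lemma}\label{lem:dec}
The field can be realized as $u=\sum_{n\ge0}u_n$, where the $u_n$ are independent, centered, stationary, divergence-free Gaussian fields, and
\begin{equation}\label{eq:var}
\E|\nabla^ju_n(t,x)|^2\le C_j\ell_n^{2\alpha-2j},\qquad j,n\ge0.
\end{equation}
For $n\ge1$, the covariance $\Gamma_n(t,x)$ of $u_n$ vanishes for $|x|\ge\ell_n$ if $\beta<1/2$, and for $|t|\ge\ell_n^\theta$ if $\beta\ge1/2$.
\end{lemma}

{\bf Proof.} Take an even Schwartz function $\psi\ge0$, $\psi\not\equiv0$, whose Fourier transform is supported in $[-1/2,1/2]$. For $a,\lambda>0$,
\begin{equation}\label{eq:power}
\lambda^{-a}=c_a\int_0^\infty\ell^{2a}\psi(\ell\sqrt\lambda)\,\frac{d\ell}\ell .
\end{equation}
For $b\ge0$ and in any dimension, $k\mapsto\psi(\ell\sqrt{b+|k|^2})$ is the Fourier transform of a function supported in the ball of radius $\ell/2$. This is the finite speed of propagation for the Klein--Gordon equation.

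Let $\beta\ge1/2$ and $g=\mu\la p\ra^\theta$. Applying \eqref{eq:power} to $(g^2+\omega^2)^{-1}$ gives
\[
e^{-g|t|}=\int_0^\infty k_\tau(t,g)\frac{d\tau}\tau,\qquad 
k_\tau(t,g)=\frac{c_1g\tau^2}\pi\int_\R e^{i\omega t}\psi\big(\tau\sqrt{g^2+\omega^2}\big)\,d\omega .
\]
The function $k_\tau$ is positive definite in $t$ and vanishes for $|t|\ge\tau$. Moreover, $k_\tau(0,g)\le C_J\tau g(1+\tau g)^{-J}$ for every $J$. Let $\Gamma_n$ be the part of \eqref{eq:cov} with $\ell_{n+1}^\theta<\tau\le\ell_n^\theta$, the upper limit being dropped for $n=0$. The left side of \eqref{eq:var} is then at most
\[
C\int\la p\ra^{2j-d-2\alpha}(\ell_n\la p\ra)^\theta(1+\ell_n\la p\ra)^{-J}dp\le C\ell_n^{2\alpha-2j},
\]
because $\theta>2\alpha$.

Let $0<\beta<1/2$, $\lambda=\la p\ra^2$ and $a=(d+2+2\alpha)/2$. We have
\[
\lambda^{-\beta}e^{-\mu\lambda^\beta|t|}=\int_\R e^{i\omega t}h_\omega(\lambda)\,d\omega,\qquad h_\omega(\lambda)=\frac{\mu}{\pi(\omega^2+\mu^2\lambda^{2\beta})}.
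\]
As $2\beta<1$, the function $h_\omega$ is holomorphic off $(-\infty,0]$, and Cauchy's formula gives
\[
h_\omega(\lambda)=\int_0^\infty\frac{m(\omega,b)}{\lambda+b}\,db,\qquad m(\omega,b)=\frac1\pi\,{\rm Im}\,h_\omega(-b-i0)\ge0 .
\]
By scaling, $\int m(\omega,b)\,d\omega=Cb^{-\beta}$. Two applications of \eqref{eq:power} yield
\[
\lambda^{-a}e^{-\mu\lambda^\beta|t|}=c\int e^{i\omega t}m(\omega,b)\,\ell^{2(a-\beta)}\psi(\ell\sqrt\lambda)\,\ell'^{\,2}\psi(\ell'\sqrt{\lambda+b})\,d\omega\,db\,\frac{d\ell}\ell\frac{d\ell'}{\ell'} .
\]
Let $\Gamma_n$ be the part of \eqref{eq:cov} with $\ell_{n+1}<\max(\ell,\ell')\le\ell_n$, again with no upper limit for $n=0$. The factor $|p|^2I-p\otimes p$ acts as a differential operator, so $\Gamma_n$ has the stated support. At $t=0$, the integral in $\omega$ and $b$ of $m\,\ell'^{\,2}\psi(\ell'\sqrt{\lambda+b})$ is at most $C_J\ell'^{\,2\beta}(1+\ell'\sqrt\lambda)^{-J}$. Hence the spatial spectrum of $u_n$ is bounded by $C_J|p|^2\ell_n^{2a}(1+\ell_n|p|)^{-J}$, which gives \eqref{eq:var}. For $\beta=0$, the time factor does not depend on $p$, and one application of \eqref{eq:power} suffices.~$\Box$

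\medskip
Since $\theta>2\alpha$, formula \eqref{eq:cov} gives $\E|u(t,x)-u(s,y)|^2\le C(|t-s|^{1/\theta}+|x-y|)^{2\alpha}$. By independence, each $u_n$ satisfies the same bound. The Cauchy--Schwarz inequality in Fourier variables and \eqref{eq:var} then give
$\E|\nabla^ju_n(t,x)-\nabla^ju_n(s,x)|^2\le C\ell_n^{\alpha-2j}|t-s|^{\alpha/\theta}$. We apply Dudley's bound and Gaussian concentration on unit cubes, and sum over the cubes, to get
\begin{equation}\label{eq:sup}
\Big\|\sup_{0\le t\le1,\ x\in\R^d}\la x\ra^{-1}|\nabla^ju_n(t,x)|\Big\|_{L^k(\PP)}\le C_{j,k}\sqrt{n+1}\,\ell_n^{\alpha-j}.
\end{equation}
In the same way, for each $\alpha'<\alpha$ there is a random variable $W$ with Gaussian tails such that, for $s,t\in[0,1]$,
\begin{equation}\label{eq:hol}
|u(t,x)|\le W\la x\ra,\qquad |u(t,x)-u(s,y)|\le W(\la x\ra+\la y\ra)(|t-s|^{1/\theta}+|x-y|)^{\alpha'} .
\end{equation}
For $\kappa>0$ and a continuous drift of linear growth, \eqref{eq:sde} has a strong solution, and pathwise uniqueness holds, also up to exit times \cite{V}. The solution is the limit in probability of the Euler schemes \cite{GK}, so it is jointly measurable in $u$ and $B^i$.

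\subsubsection*{The field ahead of the particles}

We follow either the first particle alone or both particles. Let $\F_t$ be generated by $B^i_s$, $X_s^i$ and all $\nabla^ju_n(s,X^i_s)$, for $s\le t$ and the particles $i$ being followed. Let $\F_t^+$ contain, in addition, the whole paths of these $B^i$. Let $Z_t$ be the largest first coordinate reached by these particles up to the time $t$. We call a point $(s,x)$ \emph{fresh} for the mode $n\ge1$ at the time $t$ if
\[
x_1>Z_t+\ell_n\quad\text{when }\beta<1/2,\qquad\qquad s\ge t+\ell_n^\theta\quad\text{when }\beta\ge1/2.
\]

\begin{lemma}\label{lem:fresh}
Let $s,s'\in[0,1]$, and let $x,x'$ be $\F_t^+$-measurable points with finite moments. On the event that $(s,x)$ is fresh for the mode $n$ at the time $t$,
\[
\E\{\nabla^ju_n(s,x)\,|\,\F_t^+\}=0,\qquad
\E\{\nabla^ju_n(s,x)\otimes u(s',x')\,|\,\F_t^+\}=\nabla^j\Gamma_n(s-s',x-x').
\]
\end{lemma}

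{\bf Proof.} Suppose that $g$, $g'$ and the generators of a $\sigma$-algebra $\G$ form a centered Gaussian family, and that $g$ is uncorrelated with the generators. Splitting $g'$ into its projection on their span and the orthogonal part, we see that
\begin{equation}\label{eq:gauss}
\E\{g|\G\}=0,\qquad\E\{gg'|\G\}=\E\{gg'\}.
\end{equation}
For $\beta\ge1/2$, let $\G\supset\F_t^+$ be generated by the Brownian paths and by all the modes up to the time $t$. Then \eqref{eq:gauss} gives the identities for deterministic points, and hence for $\G$-measurable points.

For $\beta<1/2$, let $\G_z$ be generated by the Brownian paths and by all the modes, at all times, in the half-space $\{x_1\le z\}$. Until it reaches the plane $\{x_1=z\}$, each particle coincides with the solution driven by $u(t,\min(x_1,z),x_2,\dots,x_d)$. Therefore $\mathcal A\cap\{Z_t<z\}\in\G_z$ for every $\mathcal A\in\F_t^+$, up to null sets. Partition the event of freshness into countably many $\F_t^+$-events, on each of which $Z_t<z<x_1-\ell_n$ for a fixed rational $z$. On each of them apply \eqref{eq:gauss} with $\G=\G_z$.~$\Box$

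\subsubsection*{The swept path}

The following conventions are in force until the proof of Theorem~\ref{thm:pair}. We fix $M>1$ and condition on the event
\[
\Omega_M=\{U_1\ge1/M,\ |U|\le M\},\qquad U=u(0,0).
\]
It belongs to $\F_0$, so the conditional expectations above do not change. Constants may depend on $M$. We take a small $r>0$, fix $N\ge3/\alpha$, and assume
\begin{equation}\label{eq:setting}
T=r^{2-\xi},\qquad0<\kappa\le r^\xi,\qquad|y_0|\le r .
\end{equation}
We also set $\ell_\kappa=\kappa^{1/(2-\theta)}$, so that $\ell_\kappa\le r^\xi$.

We write $W\prec b$, or $W=O_\prec(b)$, if $\|W\|_{L^k}\le C_{k,\eta}r^{-\eta}b$ for all $k<\infty$ and $\eta>0$. The constants must be uniform in $\kappa$, $y_0$, the times, the mode numbers and the test functions. This relation is preserved by products, conditional expectations and sums of $O(\log(1/r))$ terms. An event is \emph{negligible} if its probability is $O(r^k)$ for all $k$. If $W\prec b$, then $\{|W|>r^{-\eta}b\}$ is negligible. All variables below have moments bounded by powers of $1/r$, so negligible events do not affect our estimates.

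By \eqref{eq:hol} and Gronwall's lemma, $\sup_{t\le1}|X^i_t|\prec1$. It follows that $\sup_{t\le2T}|X_t^i|\prec T^{1/2}$, and so
\begin{equation}\label{eq:U}
\sup_{t\le2T}|u(t,X^i_t)-U|\prec T^{\alpha/2}.
\end{equation}
The swept path started at the time $t$ is the $\F_t^+$-measurable path
\[
\bar X^i_s=X^i_t+(s-t)u(t,X^i_t)+\sqrt{2\kappa}\,(B^i_s-B^i_t),\qquad s\ge t.
\]

\begin{lemma}\label{lem:swept}
Let $\max(\ell_\kappa,r^N)\le L\le1$, $w=L^\theta$ and $t+w\le2T$. Then
\begin{equation}\label{eq:swept}
\sup_{t\le s\le t+w}|u(s,X^i_s)-u(t,X^i_t)|\prec L^\alpha,\qquad\sup_{t\le s\le t+w}|X^i_s-\bar X^i_s|\prec L^{\alpha+\theta}.
\end{equation}
Suppose also that $\max(\ell_n,\ell_\kappa)\le r^\eta L$ for a fixed $\eta>0$. If we follow the first particle, then $(t+w,\bar X^1_{t+w})$ is fresh for the mode $n$ at the time $t$, outside a negligible event. If we follow both and $\sup_{s\le2T}|R_s|\prec r^\eta L$, the same is true for both swept paths.
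\end{lemma}

{\bf Proof.} During the time $w$ a particle moves by $O_\prec(w+\sqrt{\kappa w})=O_\prec(L)$. Thus \eqref{eq:swept} follows from \eqref{eq:hol}. Freshness is immediate for $\beta\ge1/2$. Let $\beta<1/2$, so that $w=L$ and $\ell_\kappa=\kappa$. By \eqref{eq:U}, outside a negligible event, the first component of the drift is at least $1/(2M)$ up to the time $2T$. The first coordinate of $X^i_t$ then lies below its running maximum by at most
\[
\sup_{s\le t}\Big[\sqrt{2\kappa}\,(B^i_s-B^i_t)_1-\frac{t-s}{2M}\Big]\prec\kappa\le r^\eta L .
\]
The running maxima of the two particles differ by at most $\sup|R_s|$. The swept path advances by at least $L/(2M)$, up to a Brownian increment that is $O_\prec(r^{\eta/2}L)$. This advance exceeds the sum of $\ell_n$ and the previous errors.~$\Box$

\section{Averaging of the long and the short modes}\label{s:hom}

For a path $g$ on $[0,2T]$, set
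\[
\|g\|_\nu=\sup_t|g(t)|+\sup_{s<t}\frac{|g(t)-g(s)|}{((t-s)/T)^\nu}.
\]
We use Young's inequality \cite{Y}: if $\nu+\nu'>1$, then
\begin{equation}\label{eq:young}
\Big\|\int_0^{\cdot}g\,dI\Big\|_{\nu'}\le C_{\nu,\nu'}\|g\|_\nu\|I\|_{\nu'} ,
\end{equation}
and the same holds on each subinterval $[0,\tau]$. By \eqref{eq:sup}, the modes with $\ell_n<r^N$ contribute $O_\prec(r^3)$ in total to the velocity of a particle. This is smaller than all the errors in this section, and we do not mention them again. There remain $O(\log(1/r))$ modes.

\subsubsection*{One particle}

Let $I^i_{n,j}(t)=\int_0^t\nabla^ju_n(s,X_s^i)\,ds$.

\begin{lemma}\label{lem:one}
Let $\ell_n\ge r^N$, $\ell=\max(\ell_n,\ell_\kappa)$ and $b_n=r\big[(\ell/r)^{\xi/2}+(\ell/r)^{\xi-1}\big]$. For every $\eta>0$ there is $\nu'>1/2$ such that, for each $j\ge0$,
\[
\|I^i_{n,j}\|_{\nu'}\prec r^{-\eta}\ell_n^{-j}b_n .
\]
\end{lemma}

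{\bf Proof.} It is enough to treat $X=X^1$, and we follow only this particle. Indeed, outside a negligible event, $u(0,y_0)$ satisfies the conditions defining $\Omega_{2M}$, so the result for $X^2$ follows by translation.

Let $\varphi=\ell_n^j\nabla^ju_n$. By \eqref{eq:sup}, $\varphi\prec\ell_n^\alpha$ and $\nabla\varphi\prec\ell_n^{\alpha-1}$, uniformly on balls of radius $O_\prec(1)$. Fix $\eta'>0$, and put $L=r^{-\eta'}\ell$ and $w=L^\theta$. We claim that, if $s=t+w\le2T$, then
\begin{equation}\label{eq:drift}
\E\{\varphi(s,X_s)\,|\,\F_t\}\prec r^{-\eta'}L^{\xi-1}.
\end{equation}
In this case $L\le1$ and $n\ge1$. By Lemmas~\ref{lem:fresh} and~\ref{lem:swept}, $\E\{\varphi(s,\bar X_s)|\F_t\}$ is smaller than any power of $r$. It remains to compare $X_s$ with $\bar X_s$. If $\ell=\ell_n$, then \eqref{eq:swept} gives
\[
\varphi(s,X_s)-\varphi(s,\bar X_s)\prec\ell^{\alpha-1}L^{\alpha+\theta}\le r^{-\eta'}L^{\xi-1}.
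\]
If $\ell=\ell_\kappa$, we compare laws. Let $P$ and $Q$ be the laws of $X_s$ and $\bar X_s$, given $\F_t$ and all the modes. By Girsanov's theorem, their relative entropy is at most the conditional expectation of
\[
\frac1{4\kappa}\int_t^s|u(s',X_{s'})-u(t,X_t)|^2ds'\prec\frac{L^\xi}{\kappa}\le r^{-\eta'}L^{2(\alpha+\theta-1)} .
\]
Relative entropy dominates the squared Hellinger distance, so that
\[
\Big|\int\varphi\,d(P-Q)\Big|^2\le2\,{\rm Ent}(P|Q)\int|\varphi|^2d(P+Q).
\]
Since $\varphi\prec L^\alpha$, we obtain \eqref{eq:drift} again.

Let $Y_k$ be the integral of $\varphi(s,X_s)$ over $[kw,(k+1)w]\subset[0,2T]$, with $k\ge1$. It is $\F_{(k+1)w}$-measurable, and
\[
Y_k\prec wL^\alpha,\qquad\E\{Y_k|\F_{(k-1)w}\}\prec r^{-\eta'}wL^{\xi-1}.
\]
After we subtract these conditional means, the even terms are martingale differences, and so are the odd terms. Burkholder's inequality gives, for $0\le t_1\le t_2\le2T$,
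\[
\int_{t_1}^{t_2}\varphi(s,X_s)\,ds\prec L^\alpha\sqrt{w(t_2-t_1)}+r^{-\eta'}L^{\xi-1}(t_2-t_1).
\]
Here the first block and the incomplete blocks contribute $O_\prec(L^\alpha\min(w,t_2-t_1))$, which also covers the case $w>2T$. As $\eta'$ is arbitrary, the integral is $O_\prec(b_n((t_2-t_1)/T)^{1/2})$. Kolmogorov's criterion yields $\|\ell_n^jI^1_{n,j}\|_\nu\prec b_n$ for all $\nu<1/2$. We conclude by interpolating with the trivial bound $\|\ell_n^jI^1_{n,j}\|_1\prec1\le r^{-N}b_n$.~$\Box$

\subsubsection*{Two particles}

Write $\delta u_n(t)=u_n(t,X^2_t)-u_n(t,X_t^1)$. For a short mode we use $\delta u_n\,dt=dI^2_{n,0}-dI^1_{n,0}$. For a long mode we use Taylor's formula
\begin{equation}\label{eq:taylor}
\delta u_n\,dt=\sum_{j=1}^{J-1}\frac1{j!}R_t^{\otimes j}\cdot dI^1_{n,j}+O_\prec(\ell_n^{\alpha-J})\,|R_t|^J\,dt ,
\end{equation}
in which the last bound is uniform in $t$.

\begin{lemma}\label{lem:upper}
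For every $\nu<1/2$, we have $\|R\|_\nu\prec r$.
\end{lemma}

{\bf Proof.} We may assume that $\nu$ is as close to $1/2$ as needed. Fix $0<\delta<1/2$ and $\delta<\delta'<2\delta/\xi$. Let $L=r^{1-\delta}$, and let $\tau$ be the first time when $|R_t|=L$, or $2T$ if that is earlier.

The initial value and the Brownian part of $R$ have norm $O_\prec(r)$, as $\kappa T\le r^2$. If $\ell_n\le r^{1-\delta'}$, then $b_n\le2r^{1-\delta'\xi/2}$. If $\ell_n>r^{1-\delta'}$, we use \eqref{eq:taylor} with $J(\delta'-\delta)\ge3$, so that the remainder is $O_\prec(r^3)$ on $[0,\tau]$. On this interval $\|R^{\otimes j}\|_\nu\le C_jL^{j-1}\|R\|_\nu$, while
\[
L^{j-1}\ell_n^{-j}b_n\le2(r/\ell_n)^{1-\xi/2}\le2r^{\delta'(1-\xi/2)}.
\]
Hence \eqref{eq:young} and Lemma~\ref{lem:one} give, for the (finite) norm on $[0,\tau]$,
\[
\|R\|_\nu\le W+W'\|R\|_\nu,\qquad W\prec r^{1-\delta'\xi/2-\eta},\quad W'\prec r^{\delta'(1-\xi/2)-\eta}.
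\]
If $\eta$ is small, then $W\le L/4$ and $W'\le1/2$ outside a negligible event. In that case $\|R\|_\nu\le L/2$, which forces $\tau=2T$. Since $\delta$ is arbitrary, the lemma follows.~$\Box$

\medskip
Let $0<\gamma\le\xi-1$ be a small number, to be fixed in the next section. The \emph{critical modes} are
\[
\CC=\{n:\ r^{1+\gamma}<\ell_n\le r^{1-\gamma}\}.
\]
A \emph{test function} is a function $f\in C^3(\R^d)$, which may depend measurably on $U$, such that $|\nabla^jf|\le r^{-j}$ for $0\le j\le3$.

\begin{proposition}\label{prop:hom}
For any test function $f$,
\[
\sup_{t\le2T}\Big|\sum_{n\notin\CC}\int_0^t\nabla f(R_s)\cdot\delta u_n(s)\,ds\Big|\prec r^{\gamma(\xi-1)}+r^{\gamma(1-\xi/2)} .
\]
\end{proposition}

{\bf Proof.} By Lemma~\ref{lem:upper}, $\|\nabla f(R)\otimes R^{\otimes j}\|_\nu\prec r^{j-1}$ for $j\ge0$ and $\nu<1/2$. We apply \eqref{eq:young} and Lemma~\ref{lem:one}, with $\eta$ arbitrarily small. A mode with $\ell_n\le r^{1+\gamma}$ contributes $O_\prec(b_n/r)=O_\prec(r^{\gamma(\xi-1)})$, because $\ell_\kappa\le r^{1+\gamma}$ too. For $\ell_n>r^{1-\gamma}$, take $J\ge3/\gamma$ in \eqref{eq:taylor}. The remainder contributes $O_\prec(r^2)$, and the $j$-th term contributes $O_\prec(r^{j-1}\ell_n^{-j}b_n)=O_\prec(r^{\gamma(1-\xi/2)})$.~$\Box$

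\section{The diffusion at the critical scale}\label{s:crit}

\subsubsection*{The diffusion matrix}

The covariance of an increment of $u_n$, carried along with the velocity $U$, is
\[
K_n(s,y)=2\Gamma_n(s,sU)-\Gamma_n(s,sU+y)-\Gamma_n(s,sU-y),\qquad s\ge0.
\]
With $\hat p=p/|p|$, the small-scale form of $K=\sum_nK_n$ is
\[
K_*(s,y)=\int_{\R^d}2(1-\cos p\cdot y)\,e_*(s,p)\,\frac{I-\hat p\otimes\hat p}{|p|^{d+2\alpha}}\,dp,\qquad
e_*=\begin{cases}\cos(sp\cdot U),&\beta<1/2,\\ \cos(sp\cdot U)e^{-\mu|p|s},&\beta=1/2,\\ e^{-\mu|p|^\theta s},&\beta>1/2.\end{cases}
\]
We define
\[
D(y)=\int_0^\infty K_*(s,y)\,ds,\qquad\LL f(y)=D(y):\nabla^2f(y)+2\kappa\Delta f(y).
\]
Let $\V=U^\perp$ if $\beta<1/2$, and $\V=\R^d$ otherwise. Let $\Pi$ be the orthogonal projection on $\V$, and $m=\dim\V$. By \eqref{eq:ass}, $m\ge2$. In this section $L=r^{1-2\gamma}$ and $w=L^\theta$. Constants $C$ in exponents do not depend on $\gamma$.

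\begin{lemma}\label{lem:D}
(i) The matrix $D$ is well defined, and $\Pi D(y)\Pi=A(\Pi y)$, where
\begin{equation}\label{eq:A}
A(y)=\int_\V(1-\cos p\cdot y)(\Pi-\hat p\otimes\hat p)\frac{h(\hat p)}{|p|^{m+\xi}}\,dp ,
\end{equation}
and $h$ is smooth and positive, with bounds uniform on $\Omega_M$.

(ii) If $\gamma$ is small enough, there is $c>0$ such that, for $t\le2T$,
\[
\sum_{n\in\CC}\int_0^wK_n(s,R_t)\,ds=D(R_t)+O_\prec(r^{\xi+c}).
\]
\end{lemma}

{\bf Proof.} First, we have
\begin{equation}\label{eq:tail}
|K_*(s,y)|\le C\min\big(|y|^{2\alpha},\ |y|^2s^{(2\alpha-2)/\theta}\big).
\end{equation}
The first bound follows by scaling. For $\beta\ge1/2$, so does the second, using $1-\cos p\cdot y\le|p|^2|y|^2$. For $\beta<1/2$, $K_*$ is the second difference at $sU$, with the step $y$, of a function that is homogeneous of degree $2\alpha$ and smooth away from the origin. This gives the second bound when $s|U|\ge2|y|$, and otherwise it follows from the first. As $\xi<2$, the right side of \eqref{eq:tail} is integrable in $s$.

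For $\beta\ge1/2$, Fubini's theorem gives \eqref{eq:A}, with $h=2\mu/(\mu^2+(\hat p\cdot U)^2)$ if $\beta=1/2$, and $h=2/\mu$ if $\beta>1/2$. For $\beta<1/2$, $K_*(\cdot,y)$ is the Fourier transform of the even function
\[
\omega\mapsto\frac1{|U|}\int_{\{p\cdot U=\omega\}}2(1-\cos p\cdot y)\frac{I-\hat p\otimes\hat p}{|p|^{d+2\alpha}}\,dp .
\]
This function is integrable. It is continuous by dominated convergence, since $2\alpha<1$. Fourier inversion at $\omega=0$ gives \eqref{eq:A} with $h=2\pi/|U|$.

We turn to (ii). By \eqref{eq:var}, $|K_n|\le C\ell_n^{2\alpha}\min(1,|y|^2\ell_n^{-2})$. For $n\ge1$, $K_n(\cdot,y)$ is supported in at most three intervals of length $C\ell_n^\theta$. Hence
\[
\sum_{n\notin\CC}\int_0^w|K_n|\,ds+\int_w^\infty|K_*|\,ds\le Cr^{(1+\gamma)\xi}+C|y|^2r^{-(1-\gamma)(2-\xi)} .
\]
At $y=R_t$, this is $O_\prec(r^{\xi+\gamma(2-\xi)})$ by Lemma~\ref{lem:upper}. Next, $K$ is obtained from $K_*$ by replacing $e_*$ with $(|p|/\la p\ra)^{d+2+2\alpha}\cos(sp\cdot U)e^{-\mu\la p\ra^{2\beta}s}$. The two factors differ by at most $C\min(1,|p|^{-1}+s+s|p|^{\theta'})$. Here $\theta'=2\beta$, $0$ and $1$ in the three respective cases, so $0<\theta-\theta'\le1$. Using $\min(1,x)\le x^{\alpha/2}$ and scaling, we get
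\[
\int_0^w|K-K_*|\,ds\le Cw|y|^{2\alpha}\big(|y|+w+w|y|^{-\theta'}\big)^{\alpha/2}.
\]
The right side is bounded by a sum of positive powers of $|y|$. At $y=R_t$ it is $O_\prec(r^{\xi+\alpha(\theta-\theta')/2-C\gamma})$.~$\Box$

\subsubsection*{An approximate Dynkin formula}

From now on we follow both particles.

\begin{proposition}\label{prop:dynkin}
There is $c_0>0$, depending only on $\alpha$ and $\beta$, with the following property. Under \eqref{eq:setting}, for all test functions $f$ and all $\F_t$-stopping times $\sigma\le\tau\le T$,
\[
\Big|\E\Big\{f(R_\tau)-f(R_\sigma)-\int_\sigma^\tau\LL f(R_t)\,dt\Big\}\Big|\le Cr^{c_0}.
\]
\end{proposition}

{\bf Proof.} Let $v=\sum_{n\in\CC}u_n$ and $G_s=\nabla f(R_s)\cdot(v(s,X^2_s)-v(s,X^1_s))$. The $B^i$ are $\F_t$-Brownian motions. By It\^o's formula and Proposition~\ref{prop:hom}, it suffices to compare $\E\int_\sigma^\tau G_s\,ds$ with $\E\int_\sigma^\tau D:\nabla^2f(R_t)\,dt$.

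Put $\chi=\alpha+\theta-1>0$. For small $\gamma$ we have $w\le T$ and $w\sup_{s\le2T}|G_s|\prec r^{\chi-C\gamma}$. Up to this error, $\int_\sigma^\tau G_s\,ds$ equals $\int_\sigma^\tau G_{t+w}\,dt$. Since $\{\sigma\le t<\tau\}\in\F_t$ and $T=r^{2-\xi}$, it is enough to show that, for some $c>0$,
\begin{equation}\label{eq:goal}
\E\{G_{t+w}\,|\,\F_t^+\}=D(R_t):\nabla^2f(R_t)+O_\prec(r^{\xi-2+c}),\qquad t\le T.
\end{equation}

Let $s=t+w$. Then $G_s=\Phi(X_s^1,X_s^2)$, with
\[
\Phi(x^1,x^2)=\nabla f(x^2-x^1)\cdot(v(s,x^2)-v(s,x^1)).
\]
By \eqref{eq:sup}, $\nabla^j\Phi\prec r^{\alpha-1-j-C\gamma}$ for $j\le2$, uniformly on balls of radius $O_\prec(1)$. By \eqref{eq:swept}, $X^i-\bar X^i\prec r^{1+\chi-C\gamma}$ on $[t,s]$. Inserting this in the equation for $X^i$, and using \eqref{eq:hol}, we get
\[
X^i_s-\bar X_s^i=\Delta^i+O_\prec(r^{\theta+\alpha(1+\chi)-C\gamma}),\qquad\Delta^i=\int_t^s\big[u(s',\bar X^i_{s'})-u(t,X^i_t)\big]ds' .
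\]
With $\bar X_s=(\bar X_s^1,\bar X_s^2)$, Taylor's formula gives
\begin{equation}\label{eq:exp}
G_s=\Phi(\bar X_s)+\sum_{i=1}^2\nabla_{x^i}\Phi(\bar X_s)\cdot\Delta^i+O_\prec(r^{\xi-2+\alpha\chi-C\gamma}).
\end{equation}
Indeed, the quadratic remainder is $O_\prec(r^{\xi-2+\chi-C\gamma})$, and the stated error comes from replacing $X_s^i-\bar X_s^i$ with $\Delta^i$.

By Lemmas~\ref{lem:swept} and~\ref{lem:upper}, outside a negligible event, both points $(s,\bar X_s^i)$ are fresh for all $n\in\CC$. We may thus apply Lemma~\ref{lem:fresh} to \eqref{eq:exp}. The term $\Phi(\bar X_s)$ has zero conditional mean. So do the terms containing $u(t,X_t^i)$, which is $\F_t$-measurable. The terms in which $\nabla_{x^i}$ falls on $v$ produce the sums $\sum_b\partial_b(\Gamma_n)_{ab}$, which vanish by incompressibility. What remains is
\begin{equation}\label{eq:rest}
\nabla^2f(\bar X^2_s-\bar X^1_s):\sum_{n\in\CC}\int_t^s\sum_{i,k=1}^2(-1)^{i+k}\,\Gamma_n(s-s',\bar X^i_s-\bar X^k_{s'})\,ds' .
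\end{equation}
By \eqref{eq:U}, uniformly in $s'\in[t,s]$,
\[
\bar X^i_{s'}-X^i_t-(s'-t)U\prec wT^{\alpha/2}+\sqrt{\kappa w}\le r^{1-C\gamma}(T^{\alpha/2}+r^\chi).
\]
Also, $|\nabla^j\Gamma_n|\le Cr^{2\alpha-j-C\gamma}$ for $n\in\CC$ and $j\le1$. Therefore \eqref{eq:rest} equals
\[
\nabla^2f(R_t):\sum_{n\in\CC}\int_0^wK_n(s',R_t)\,ds'+O_\prec\big(r^{\xi-2-C\gamma}(T^{\alpha/2}+r^\chi)\big).
\]
We now fix $\gamma$, depending only on $\alpha$ and $\beta$, so small that Lemma~\ref{lem:D}(ii) applies and all the gains above exceed $C\gamma$. This proves \eqref{eq:goal}.~$\Box$

\section{Separation and dissipation}\label{s:sep}

For a function of $\Pi y$, the operator $\LL$ reduces to $A:\nabla^2+2\kappa\Delta$ on $\V$. We therefore follow $Y_t=\Pi R_t$. The projection is needed when $\beta<1/2$: two particles lined up along $U$ pass through the same eddies, and $D$ vanishes on that line.

\subsubsection*{A Lyapunov function}

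\begin{lemma}\label{lem:lyap}
Let $q=(m+\xi-2)/2>0$. There is a smooth function $F$ on $\V\setminus\{0\}$ such that, uniformly on $\Omega_M$,
\[
A:\nabla^2F=-|y|^{-q+\xi-2},\qquad F\ge c|y|^{-q},\qquad|\nabla^jF|\le C|y|^{-q-j}\quad(0\le j\le3).
\]
\end{lemma}

{\bf Proof.} By \eqref{eq:A}, the matrix $A$ is symmetric, divergence-free, homogeneous of degree $\xi$ and smooth away from the origin. Since $m\ge2$, it is positive definite on $\V$ for $y\ne0$. Consider the functions that are homogeneous of degree $-q$ and belong to $H^1$ on the unit sphere $S$ of $\V$. They satisfy $|\nabla F|^2=q^2F^2+|\nabla_SF|^2$ on $S$. The Lax--Milgram theorem gives a unique $F$ in this class with
\[
\int_S\nabla F\cdot A\nabla\Psi=\int_S\Psi\qquad\text{for all $\Psi$ in the class}.
\]
Given $\phi\in C_c^\infty(\V\setminus\{0\})$, take $\Psi(y)=\int_0^\infty\lambda^{q-1}\phi(\lambda y)\,d\lambda$. As $2q=m+\xi-2$, the identity becomes, in polar coordinates,
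\[
\int_\V\nabla F\cdot A\nabla\phi=\int_\V|y|^{-q+\xi-2}\phi.
\]
Elliptic regularity gives the equation and the upper bounds. The choice $\Psi=\max(-F,0)$ shows that $F\ge0$. For $e\in S$ and a small $c>0$, the function $F+c(|y-e|^2-1/4)$ is a supersolution in the ball $|y-e|<1/2$, and is nonnegative on its boundary. Hence $F(e)\ge c/4$.~$\Box$

\subsubsection*{Crossing one scale}

Fix a small $\eps>0$, and set
\[
\delta=\frac{\eps(2-\xi)}{2q+8},\qquad\xi'=\xi(1+\eps+2\delta),\qquad a=\frac{r^{1+\eps}}4,\qquad T'=\Big(\frac r2\Big)^{2-\xi}.
\]
Let $\sigma$ be the first time when $|Y_t|\ge a$.

\begin{lemma}\label{lem:step}
If $\eps$ is small enough, there is $c>0$ such that the following holds for $\kappa\le r^{\xi'}$ and $|y_0|\le r$.

(i) $\PP\{\sigma\le T',\ |Y_T|<r^{1+\eps}\}\le Cr^c$.

(ii) If $\kappa>(r/2)^{\xi'}$ or $|y_0|>r/2$, then $\PP\{\sigma>T'\}\le Cr^c$.
\end{lemma}

{\bf Proof.} The functions used below become test functions after multiplication by $r^{C\eps}$. For small $\eps$, Proposition~\ref{prop:dynkin} thus applies to them with the error $Cr^{c_0/2}$. It may be restricted to an event known at the first stopping time, by setting both stopping times equal to $T$ on the complement.

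(i) Let $a_-=r^\delta a$ and $a_+=r^{-\delta}a$. Let $f$ be $a^qF(\Pi y)$, multiplied by a smooth cut-off that equals $1$ for $|\Pi y|\ge a_-$ and $0$ for $|\Pi y|\le a_-/2$. Since $\kappa\le Cr^{\delta\xi}a_-^\xi$, we have, for small $r$,
\[
\LL f(y)\le-\tfrac12a^q|\Pi y|^{-q+\xi-2}\qquad\text{if }|\Pi y|\ge a_- .
\]
On the event $\mathcal A=\{\sigma\le T'\}$, let $\tau_1$ be the first time $t\ge\sigma$ when $|Y_t|\notin(a_-,a_+)$, or $T$ if that is earlier. As $f(R_\sigma)\le C$, we get
\[
\E\{f(R_{\tau_1});\mathcal A\}+\tfrac12a^{\xi-2}r^{\delta(q+2-\xi)}\,\E\{\tau_1-\sigma;\mathcal A\}\le C.
\]
The first term shows that $\PP\{\mathcal A,\ |Y_{\tau_1}|=a_-\}\le Cr^{\delta q}$. The second shows that
\[
\PP\{\mathcal A,\ \tau_1=T\}\le Cr^{\eps(2-\xi)-\delta(q+2-\xi)}\le Cr^{\eps(2-\xi)/2}.
\]
On the rest $\mathcal A'$ of $\mathcal A$, we have $|Y_{\tau_1}|\ge a_+$ and $f(R_{\tau_1})\le Cr^{\delta q}$. Let $\tau_2$ be the first later time when $|Y_t|\le4a$, or $T$ if that is earlier. Then $\E\{f(R_{\tau_2});\mathcal A'\}\le Cr^{\delta q}+Cr^{c_0/2}$. If $|Y_T|<4a$, then $|Y_{\tau_2}|=4a$, and $f(R_{\tau_2})$ is bounded below by a positive constant. This proves (i).

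(ii) Suppose that $\kappa>(r/2)^{\xi'}$. Take $f(y)=|\Pi y|^2/a^2$ for $|\Pi y|\le a$, cut off smoothly outside. In this region $\LL f\ge4m\kappa/a^2$, whence $\E\{\min(\sigma,T')\}\le Ca^2/\kappa$. Therefore
\[
\PP\{\sigma>T'\}\le\frac{Ca^2}{\kappa T}\le Cr^{\eps(2-\xi)-2\delta\xi}\le Cr^{\eps(2-\xi)/2}.
\]
Suppose instead that $|y_0|>r/2$. Then $\sigma=0$ unless $|\Pi y_0|<r^\eps|y_0|$. This is impossible if $\Pi=I$. Otherwise it has probability at most $Cr^\eps$, because the direction of $U$ has a bounded density.~$\Box$

\subsubsection*{The proof of Theorem~\ref{thm:pair}}

Let $r=t^H$, so that $T=t$, $\kappa\le r^2$ and $|y_0|\le r$. Take $\eps$ so small that Lemma~\ref{lem:step} holds and $\xi'\le2$. Put $r_k=2^{-k}r$, and
\[
\mathcal A_k=\big\{|Y_{t_k}|\ge r_k^{1+\eps}\big\},\qquad t_k=r_k^{2-\xi}.
\]
Let $k_0\ge0$ be the largest integer with $\kappa\le r_{k_0}^{\xi'}$ and $|y_0|\le r_{k_0}$. It is finite because $\kappa>0$. At the scale $r_{k_0}$, both parts of Lemma~\ref{lem:step} apply, so $\PP\{\mathcal A_{k_0}^c\}\le Cr_{k_0}^c$. For $k<k_0$, the event $\mathcal A_{k+1}$ implies that $\sigma\le T'$ at the scale $r_k$. Part (i) then gives $\PP\{\mathcal A_{k+1}\setminus\mathcal A_k\}\le Cr_k^c$. Summing over $k$, we obtain $\PP\{\mathcal A_0^c\}\le Cr^c$, with a constant independent of $k_0$.

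We combine this with Lemma~\ref{lem:upper} and make the conditioning explicit:
\[
\PP\big\{r^{1+\eps}\le|R_t|\le r^{1-\eps}\ \big|\ \Omega_M\big\}\ge1-Cr^c,
\]
uniformly in $\kappa$ and $y_0$. By isotropy, the same holds with any of $\pm U_1,\dots,\pm U_d$ in place of $U_1$ in the definition of $\Omega_M$. These $2d$ events cover $\{\sqrt d/M\le|U|\le M\}$, whose probability tends to one as $M\to\infty$. We let $t\to0$ and then $M\to\infty$. Since $\eps$ is arbitrarily small, the theorem is proved.~$\Box$

\subsubsection*{The proof of Theorem~\ref{thm:diss}}

Fix $s\le t$. For $x\in\R^d$, let $X^{1,x}$ and $X^{2,x}$ solve \eqref{eq:sde} with $y_0=0$ and the velocity $(s',y)\mapsto-u(s-s',x+y)$. This field has the same law as $u$. With $\E_B$ denoting the average over the Brownian motions, we have $\rho(s,x)=\E_B\{\rho_0(x+X_s^{1,x})\}$. Since $u$ is divergence-free, $\int\E_B\{\rho_0^2(x+X_s^{1,x})\}dx=\|\rho_0\|_2^2$. We obtain the fluctuation-dissipation relation (see \cite{BGK,DE})
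\begin{equation}\label{eq:fd}
\EE_\kappa(t)\ge\EE_\kappa(s)=\frac12\int_{\R^d}\E_B\big|\rho_0(x+X^{2,x}_s)-\rho_0(x+X^{1,x}_s)\big|^2dx .
\end{equation}
Averaging over $u$ gives
\[
\E\{\EE_\kappa(s)\}=\int_{\R^d}\E\{1-\cos p\cdot R_s\}\,|\hat\rho_0(p)|^2\frac{dp}{(2\pi)^d}.
\]
The law of $R_s$ is rotation invariant, and the mean of $1-\cos p\cdot y$ over the sphere $|y|=b$ is at least $c\min(1,|p|^2b^2)$. By Theorem~\ref{thm:pair}, we can fix $s$ so that $\PP\{|R_s|\ge s^{H+1}\}\ge1/2$ for all $\kappa\le s^{2H}$. This proves (i).

For (ii), choose a ball $Q$ on which $|\nabla\rho_0|\ge c>0$. By Theorem~\ref{thm:pair}, rotation invariance and \eqref{eq:hol}, the inequalities
\[
|\nabla\rho_0(x)\cdot R_s|\ge s^{H+1/5},\qquad|R_s|\le s^{H-1/10},\qquad|X^1_s|+|X_s^2|\le s^{1/2}
\]
hold with probability $1-o(1)$ as $s\to0$, uniformly in $x\in Q$ and $\kappa\le s^{2H}$. For small $s$ they imply
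\[
|\rho_0(x+X^2_s)-\rho_0(x+X^1_s)|\ge s^{H+1/5}-Cs^{H+2/5}\ge s^{H+1}.
\]
Fubini's theorem and Markov's inequality, applied to \eqref{eq:fd}, now give
\[
\sup_{0<\kappa\le s^{2H}}\PP\big\{\EE_\kappa(t)<\tfrac14|Q|s^{2H+2}\big\}\to0\qquad\text{as }s\to0 .
\]
This is the first assertion of (ii). Finally, by Fatou's lemma, for every $\delta>0$,
\[
\PP\{\EE_{\kappa_n}(t)\to0\}\le\liminf_n\PP\{\EE_{\kappa_n}(t)\le\delta\},
\]
and the second assertion follows as $\delta\to0$.~$\Box$

\end{document}
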